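# Graham's factor 2 is optimal unless P = NP

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that makespan scheduling with precedence constraints on identical machines is NP-hard to approximate within $2-\varepsilon$, even for unit jobs. This matches Graham's 1966 algorithm and improves the NP-hardness factor $4/3$ from 1978. We also prove that the non-preemptive problem has no approximation scheme on any fixed number $m\ge2$ of machines unless P = NP, even with job lengths 1 and 2. Both results follow from a new polynomial-size PCP, which shows that a gap version of bipartite vertex expansion is NP-hard.

## 1. Introduction

In $P|\mathrm{prec}|C_{\max}$, partially ordered jobs must be scheduled without preemption on $m$ identical machines so as to minimize the makespan. We write $Pm$ when $m$ is fixed.

### Previous results

**When $m$ is part of the input.** List scheduling is a $(2-1/m)$-approximation [G66]. The best known NP-hardness factor is $4/3$, due to Lenstra and Rinnooy Kan [LRK78]. Closing this gap is the first of Schuurman and Woeginger's ten open problems [SW99].

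Svensson [S11] proved hardness $2-\varepsilon$ under a hypothesis of Bansal and Khot [BK09]. That hypothesis adds an expansion requirement to the Unique Games Conjecture. To our knowledge it does not follow from the recently announced proof of the conjecture [O26a], which we do not use.

**When $m$ is fixed.** For unit jobs, Levey and Rothvoss [LR16] gave a superpolynomial-time approximation scheme, later accelerated by Li [L21]. Exact polynomial algorithms have now been announced [O26b, J26].

Levey and Rothvoss asked whether arbitrary job lengths also admit a $(1+\varepsilon)$-approximation. Kulkarni, Li, Tarnawski and Ye [KLTY20] obtained one when preemption without migration is allowed. They left the non-preemptive case open, even for $m=2$. There, only exact optimization was known to be NP-hard [U75].

### New results

"NP-hard to distinguish" always refers to a deterministic polynomial-time reduction from 3SAT.

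**Theorem 1.** For every integer $T\ge3$, it is NP-hard to distinguish instances of $P|\mathrm{prec},p_j=1|C_{\max}$ with $\mathrm{OPT}\le T$ from those with $\mathrm{OPT}\ge 2T-2$. In particular, approximation within $2-\varepsilon$ is NP-hard for every $\varepsilon>0$.

The value $2T-2$ is best possible for every $T$ (Section 2.1).

**Theorem 2.** There is an $\varepsilon_0>0$ such that, for every fixed $m\ge2$, the problem $Pm|\mathrm{prec},p_j\in\{1,2\}|C_{\max}$ is NP-hard to approximate within $1+\varepsilon_0$.

Thus even a quasi-polynomial approximation scheme for two machines would put NP in quasi-polynomial time.

Both theorems follow from the next one. We write $\mu(S)$ for the fraction of its ground set that $S$ occupies, and $\mathcal N(S)$ for the neighbourhood of $S$.

**Theorem 3.** For all $\gamma,\tau\in(0,1)$ there is a rational $\beta\in(0,\gamma]$ such that the following cases are NP-hard to distinguish for a bipartite graph with sides $A,B$.

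- **Yes:** some $S\subseteq A$ has $\mu(S)\ge\beta$ and $\mu(\mathcal N(S))\le\gamma$.
- **No:** every $S\subseteq A$ with $\mu(S)\ge\tau\beta$ has $\mu(\mathcal N(S))\ge1-\gamma$.

Khot and Saket [KS16], building on Khot's quasi-random PCP [K06], proved hardness of this gap assuming $\mathrm{NP}\not\subseteq\bigcap_{\varepsilon>0}\mathrm{DTIME}(2^{n^\varepsilon})$. Hair and Sahai [HS26] gave a related reduction running in time $\exp(n^{o(1)})$. Our reduction runs in polynomial time. Section 6 gives consequences for Densest $k$-Subgraph and Balanced Biclique.

### Method

As in [K06, KS16], we need PCP proofs that have constant degree along a well-mixing family of lines. Constant degree along *all* lines forces superpolynomial length.

The key observation is that $O(N)$ directions in $\mathbb F_q^N$ suffice for mixing, while the polynomials that are affine along these directions still form a space of dimension $2^{\Omega(N)}$. With $q$ constant and $N=O(\log n)$, this gives polynomial length.

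Section 2 derives Theorems 1 and 2 from Theorem 3. Section 3 studies these polynomials, Section 4 builds a two-prover game from them, and Section 5 proves Theorem 3. Apart from textbook facts, the only external result used is parallel repetition.

## 2. The scheduling reductions

With integer job lengths, rounding start times down preserves feasibility, so we assume integer start times. Step $t$ is the interval $[t-1,t)$.

Duplicating all vertices on one side equally often preserves both cases of Theorem 3. We may therefore impose divisibility conditions on $|A|$ and $|B|$, and assume $\mu(S)=\beta$ in the Yes case.

### 2.1 Proof of Theorem 1

We build $K=T-1$ layers, each with slightly more than $m$ jobs. In the Yes case, the overflow of each layer can run alongside most of the next layer. In the No case, it blocks almost all of the next layer. This iterates the counting idea of [LRK78] at rapidly increasing scales.

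**Parameters.** Put $\beta_K=1/2$, $A_K=\{0,1\}$ and $S_K=\{0\}$. For $i=K-1,\dots,1$ in turn:

1. Choose $0<\gamma_i\le\beta_{i+1}/16$. If $i<K-1$, also require $2\gamma_iM_{i+1}\le\gamma_{i+1}$.
2. Apply Theorem 3 to the input formula with $\gamma=\gamma_i$ and $\tau=1/16$. This gives $\beta_i\le\gamma_i$ and a graph $(A_i,B_i)$.
3. Choose an integer $M_i$ with $(1-\beta_i/16)^{M_i}\le\gamma_i$.

**Construction.** Let $R_1$ be a single point and let $R_{i+1}=R_i^{M_i}\times B_i$. Layer $L_i$ consists of equally many copies of each pair in $R_i\times A_i$, with
$$|L_i|=(1+\beta_i/2)m .$$
All parameters are constants, so a polynomially large $m$ meets the divisibility requirements.

A job $(r,a)\in L_i$ precedes a job $((r_1,\dots,r_{M_i},b),a')\in L_{i+1}$ when $r\in\{r_1,\dots,r_{M_i}\}$ and $b\in\mathcal N(a)$.

**Yes case.** Let $S_i\subseteq A_i$ be the promised sets. Put $Z_1=\emptyset$ and
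$$Z_{i+1}=\{(r_1,\dots,r_{M_i},b):\ \text{some } r_j\in Z_i,\ \text{or } b\in\mathcal N(S_i)\}.$$
By induction, $\mu(Z_{i+1})\le M_i\,\mu(Z_i)+\gamma_i\le2\gamma_i$.

Call $(r,a)\in L_i$ *late* if $r\in Z_i$ or $a\in S_i$. Every successor of a late job is late. The late fraction of $L_i$ lies between $\beta_i$ and $9\beta_i/8$.

Run the late jobs of $L_i$ in step $i+1$ and its other jobs in step $i$. This respects precedence. With $\beta_0=0$, the load in step $i\le K$ is at most
$$(1-\beta_i)(1+\beta_i/2)m+2\beta_{i-1}m\le m.$$
The load in step $K+1$ is at most $\frac9{16}\cdot\frac54m<m$. Hence $\mathrm{OPT}\le T$.

**No case.** We first show that, for $i<K$, any set containing at least a $\beta_i/8$ fraction of $L_i$ has at least a $1-2\gamma_i$ fraction of $L_{i+1}$ as successors.

Project the set to $R_i\times A_i$. At least a $\beta_i/16$ fraction of the $r\in R_i$ have a fibre of measure at least $\beta_i/16$. A random tuple $(r_1,\dots,r_{M_i})$ contains such an $r$ with probability at least $1-\gamma_i$. A random $b$ is then adjacent to that fibre with probability at least $1-\gamma_i$. This proves the claim.

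Fix a schedule. Let $t_i$ be the first step after which less than a $\beta_i/8$ fraction of $L_i$ is unfinished. By the claim, at most a $2\gamma_i$ fraction of $L_{i+1}$ runs in steps up to $t_i$. After step $t_i+1$, the finished fraction of $L_{i+1}$ is therefore at most
$$2\gamma_i+\frac1{1+\beta_{i+1}/2}\le\frac{\beta_{i+1}}8+1-\frac{\beta_{i+1}}3<1-\frac{\beta_{i+1}}8 .$$
So $t_{i+1}\ge t_i+2$. The same count gives $t_1\ge2$. Hence $\mathrm{OPT}\ge2K=2T-2$. ∎

**Tightness.** If $\mathrm{OPT}=T\ge2$, list scheduling with priority to the longest remaining chain takes at most $2T-2$ steps.

Indeed, if it has $T$ steps in which all machines are busy, it is optimal. Otherwise it has at most $T-1$ such full steps, and every other step shortens the longest remaining chain. This gives the bound $2T-1$. Equality requires a chain of length $T$, and that no full step shortens the longest chain.

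At most $m$ jobs begin chains of length $T$, so the first step does shorten the longest chain. In the equality case that step is therefore not full, and it runs all minimal jobs. The remaining instance has optimum at most $T-1$, so it takes at most $2T-3$ further steps.

### 2.2 Proof of Theorem 2

Use Theorem 3 with $\gamma=1/4$ and $\tau=1/2$. Arrange that $|A|=|B|=(m-1)n$, where $n/4$ and $\beta n$ are integers. Each $b\in B$ is a job of length 2. Each $a\in A$ is a unit job preceded by its neighbours.

Add a *backbone*: a sequence of layers of unit jobs, in which each layer entirely precedes the next. A *narrow* layer has one job and a *wide* layer has $m$ jobs. The backbone has three phases:

1. $n/2$ narrow layers.
2. $2\beta n+1$ alternating layers, beginning and ending with a wide one.
3. $3n/2+(1-\beta)n$ narrow layers.

There are $H=3n+\beta n+1\le4n$ layers. The total work in the instance is exactly $mH$.

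**Yes case.** Run one backbone layer per step. During phase 1, use the other $m-1$ machines for a quarter of $B$ that contains $\mathcal N(S)$. Run $S$ in the narrow steps of phase 2. During phase 3, run the rest of $B$ and then the rest of $A$. The makespan is $H$.

**No case.** Suppose the makespan is $H+\Delta$ with $\Delta<\beta n/8$. Call a layer *prompt* if it finishes exactly one step after the previous layer. At most $\Delta$ layers are not prompt.

By the end of phase 2, the work done outside the backbone is at most
$$(m-1)(n/2+\beta n)+m\Delta<(m-1)n.$$
So less than half of $B$ is finished, and hence fewer than $\beta|A|/2$ jobs of $A$ have run.

At least $\beta n-2\Delta$ narrow layers of phase 2 are prompt and have two prompt neighbours. Such a layer runs between two steps that the backbone fills completely. Its other $m-1$ slots cannot hold a job of length 2, so they are idle or hold jobs of $A$. The whole schedule has $m\Delta$ idle slots. Therefore
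$$(m-1)(\beta n-2\Delta)\le(m-1)\beta n/2+m\Delta .$$
This forces $\Delta\ge\beta n/8$, a contradiction. Thus $\mathrm{OPT}\ge(1+\beta/32)H$, and $\beta$ does not depend on $m$. ∎

## 3. Low degree along a spread set of directions

Let $F=\mathbb F_q$, where $q=2^s$. A function $f$ on an $F$-vector space has *degree at most $d$ along $u$* if $c\mapsto f(z+cu)$ is a polynomial of degree at most $d$ for every $z$.

If this holds along $u_1,\dots,u_j$, interpolation shows that $f(z+\sum c_iu_i)$ is a polynomial of degree at most $d$ in each $c_i$. In particular, $f$ has degree at most $jd$ along every vector in their span.

A distribution of directions is *$\lambda$-spread* if every hyperplane through the origin has probability at most $\lambda$. For a real function $g$, put $\mathsf T_ug(z)=\mathbb E_c\,g(z+cu)$. This operator fixes the character $(-1)^{\mathrm{Tr}\,\theta(z)}$ if the linear functional $\theta$ vanishes at $u$, and annihilates it otherwise. So for a $\lambda$-spread distribution,
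$$\mathbb E_u\|\mathsf T_ug-\mathbb Eg\|_2^2\le\lambda\operatorname{Var}g. \tag{1}$$

**Lemma 4 (distance).** Suppose $f\ne0$ has degree at most $d$ along every direction in the support of a $\lambda$-spread distribution. Then its support $S$ has $\mu(S)\ge1-d/q-\lambda$.

*Proof.* A line in one of these directions through a point of $S$ contains at most $d$ zeros of $f$. With (1), this gives
$$(1-d/q)\mu(S)\le\mathbb E_u\langle1_S,\mathsf T_u1_S\rangle\le\mu(S)^2+\lambda\mu(S).\qquad∎$$

The next proof uses iterated local correction, as in [FS95, BSVW03]. Let $f_u$ be a nearest function to $f$ of degree at most $d$ along $u$. Let $\delta_u(f)$ be the fraction of points where $f$ and $f_u$ differ.

**Lemma 5 (testing).** Let $\varepsilon=1/(100(d+1))$, $\lambda\le\varepsilon^2/200$ and $q\ge4(d+1)$. Let $u$ be drawn from a $\lambda$-spread distribution. Suppose an $F^4$-valued function $f$ satisfies $\mathbb E_u\delta_u(f)\le\delta\le\varepsilon/8$. Then some $f^*$ within distance $12\delta$ of $f$ has degree at most $d$ along $u$ with probability at least $1-4\delta/\varepsilon$.

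*Proof.* Write $S_u=\{z:f(z)\ne f_u(z)\}$. We claim that $f_u(z)=f_{u'}(z)$ whenever the four functions
$$\mathsf T_u1_{S_{u'}},\qquad \mathsf T_{u'}1_{S_u},\qquad \mathsf T_u\mathsf T_{u'}1_{S_{u'}},\qquad \mathsf T_{u'}\mathsf T_u1_{S_u} \tag{2}$$
are all at most $\varepsilon$ at $z$.

Consider the array of points $z+cu+c'u'$, with rows in direction $u$. The functions $f_u$ and $f_{u'}$ differ on at most a $2\varepsilon$ fraction of it. Choose $d+1$ rows, each with disagreement at most $4\varepsilon$. Interpolate $f_u$ on these rows by a polynomial $p(c,c')$ of individual degree at most $d$. Then $p=f_{u'}$ on all but a $4(d+1)\varepsilon=1/25$ fraction of the columns.

Symmetrically, some such $p'$ equals $f_u$ on all but a $1/25$ fraction of the rows. So $p$ and $p'$ differ on at most a $1/10$ fraction of the array, which forces $p=p'$.

On the row through $z$, the function $f$ is within $\varepsilon+1/25\le1/20$ of $p$. Hence $f_u=p$ on this row. Likewise $f_{u'}=p$ on the column through $z$. This proves the claim.

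Now maintain a function $f$ and a set $\mathcal G$ of directions, initially all directions. Put $\Phi=\mathbb E_u[1_{\mathcal G}(u)\delta_u(f)]$. Each round will at least halve $\Phi$.

A round first deletes from $\mathcal G$ all $u$ with $\delta_u(f)>\varepsilon/2$. These have probability at most $2\Phi/\varepsilon$. The total deleted over all rounds is thus at most $4\delta/\varepsilon\le1/2$, so the distribution conditioned on $\mathcal G$ is $2\lambda$-spread.

Draw $u,u'$ independently from this conditional distribution, and put $\bar\delta=\mathbb E_u\delta_u(f)\le2\Phi$. Stop if $\bar\delta=0$. Otherwise, by (1) and Chebyshev's inequality, each quantity in (2) exceeds $\varepsilon$ with probability at most $8\lambda\bar\delta/\varepsilon^2$ over $z,u,u'$. Hence
$$\mathbb E_{u,u'}\operatorname{dist}(f_u,f_{u'})\le\bar\delta/6 .$$
By Markov's inequality, some $u$ has both $\delta_u(f)\le3\bar\delta$ and $\mathbb E_{u'}\operatorname{dist}(f_u,f_{u'})\le\bar\delta/2$. Replace $f$ by $f_u$. This moves $f$ by at most $6\Phi$ and at least halves $\Phi$.

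Since $\Phi$ takes finitely many values, the process stops. The total movement is at most $12\delta$. ∎

The following lemma is what makes our reduction polynomial. Its dimension count is a Hilbert-series estimate in the style of [F85]. For a set $S$ of variable indices, write $\partial_S=\prod_{k\in S}\partial_k$ and $\omega_S=\prod_{k\in S}\omega_k$.

**Lemma 6 (dimension).** Fix $\lambda$ with $1/\lambda$ a positive integer, and fix $q\ge\max(2^{2/\lambda},512/\lambda)$. Given $n$, one can compute in time $\mathrm{poly}(n)$:

- an integer $N_0=O(\log n)$ and a $\lambda$-spread multiset $\mathcal V_0\subseteq F^{N_0}$;
- a vector $\omega\in F^{N_0}$;
- multilinear polynomials $\varphi_1,\dots,\varphi_n,\chi_1,\dots,\chi_n$ in $N_0$ variables, all homogeneous of the same degree $g$.

For each of these polynomials $p$ and each $v\in\mathcal V_0$, the formal polynomial $p(y+cv)$ has degree at most 1 in $c$. Moreover,
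$$\sum_{|S|=g}\omega_S(\partial_S\chi_i)(\partial_S\varphi_j)=\mathbf 1[i=j]. \tag{3}$$

*Proof.* **Directions.** Let $D=2N_0/\lambda$. At most $2^Dq^{D-2N_0}\le q^{D-N_0}$ vectors of $F^D$ have $\lambda D$ or more zeros. So we can greedily choose $N_0$ rows in $F^D$ such that every nontrivial linear combination has fewer than $\lambda D$ zeros. The $D$ columns of this matrix form $\mathcal V_0$.

**Dimension.** Define operators by $p(y+cv)=\sum_jc^j(\partial_v^{[j]}p)(y)$. They commute with each other and preserve multilinearity. The operator $\partial_v^{[j]}$ lowers degree by $j$.

For a graded space $\mathcal C$ of polynomials and a real $\rho\in(0,1)$, put $h(\mathcal C)=\sum_i\rho^i\dim\mathcal C_i$. Suppose $\mathcal C$ is invariant under all the operators, and let $\mathcal C'$ be the kernel of $\partial_v^{[j]}$ in $\mathcal C$. Then $\mathcal C'$ is again graded and invariant. Also $\dim\mathcal C'_i\ge\dim\mathcal C_i-\dim\mathcal C_{i-j}$, so
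$$h(\mathcal C')\ge(1-\rho^j)\,h(\mathcal C).$$

Start with all multilinear polynomials, and take kernels successively for all $v\in\mathcal V_0$ and $j\ge2$. With $\rho=\lambda/32$, the resulting space $\mathcal C$ satisfies
$$\dim\mathcal C\ge h(\mathcal C)\ge(1+\rho)^{N_0}(1-2\rho^2)^D\ge \exp(\lambda N_0/128).$$
Choose $g$ with $\dim\mathcal C_g\ge \exp(\lambda N_0/128)/(N_0+1)$.

**Pairing.** Let the rows of a matrix $\Psi$ be the coefficient vectors of a basis of $\mathcal C_g$. The pairing in (3) has matrix $\Psi\,\mathrm{diag}(\omega_S)\,\Psi^{\top}$.

For indeterminate $\omega$, this matrix is nonsingular. To see this, substitute $\omega_k=y^{2^k}$ in the Cauchy–Binet formula. The columns of $\Psi$ receive distinct exponents, so the column basis of least total exponent is unique. Its term cannot cancel.

Now specialize the $\omega_k$ one at a time. Each matrix entry has degree at most 1 in $\omega_k$. A nonzero $r\times r$ minor therefore has degree at most $r$ in $\omega_k$. At each $c\in F$, it vanishes to order at least the corank of its submatrix. So some $c$ preserves rank at least $(1-1/q)r$.

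Some $\omega\in F^{N_0}$ thus gives rank at least
$$(1-1/q)^{N_0}\dim\mathcal C_g\ge \exp(\lambda N_0/256)/(N_0+1).$$
This is at least $n$ for a suitable $N_0=O(\log n)$, and linear algebra then gives (3). All searches, including the search for $\omega$, have size $2^{O(N_0)}$. ∎

## 4. An algebraic game that samples well

**Proposition 7.** There are absolute constants $d,e\in\mathbb N$ and $\delta>0$ with the following property. Fix a sufficiently small $\lambda>0$, and then a sufficiently large $q=2^s$. From a 3SAT formula one can construct, in polynomial time, an $F$-vector space $Z$ of polynomial size and a list of *blocks*.

Each block consists of a map $\iota:F^e\to Z$ and a set $\mathrm{Sat}$ of polynomial maps $x:F^e\to F^4$ of individual degree at most $d$. The set $\mathrm{Sat}$ is defined by equations that are affine in the quantities $x_i(\sigma)$ and $x_i(\sigma)x_j(\sigma)$, for $\sigma\in F^e$. Its members are constant on the fibres of $\iota$. Furthermore:

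**(a)** If the formula is satisfiable, some $\pi:Z\to F^4$ has $\pi\circ\iota\in\mathrm{Sat}$ for every block.

**(b)** If it is unsatisfiable, every $f:Z\to F^4$ satisfies
$$\mathbb E_{\rm block}\max_{x\in\mathrm{Sat}}\Pr_\sigma[x(\sigma)=f(\iota(\sigma))]\le1-\delta,$$
where an empty maximum is 0.

**(c)** For a random block and independent uniform $\sigma,\tilde\sigma$, the pair $(\iota(\sigma),\iota(\tilde\sigma))$ is within total variation distance $2/q$ of a pair $(z,z+\Delta)$. Here $z$ is uniform, $\Delta$ is independent of $z$, and every nontrivial character has expectation at most $\lambda$ in absolute value on $\Delta$.

The rest of this section proves the proposition.

### 4.1 From 3SAT to differential equations

Quadratic equations over $F$ express 3SAT. They reduce in turn to a bilinear system
$$\sum_{i,j\in[n]}a^\ell_{ij}\,\xi_i\xi'_j=b_\ell\qquad(\ell\in[n]). \tag{4}$$
Indeed, the equations $\xi_1\xi'_1=1$ and $\xi_i\xi'_1=\xi_1\xi'_i$ force $\xi_i\xi'_j=(\xi_i/\xi_1)(\xi_j/\xi_1)$. Padding makes the numbers of variables and equations equal.

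Apply Lemma 6 with a parameter at most $\lambda/2$. Let $N=5N_0$, and write $z=(z^1,\dots,z^5)\in F^N$. Let $\mathcal V$ be the distribution of $(c_1v_1,\dots,c_5v_5)$, where the $c_i\in F$ and $v_i\in\mathcal V_0$ are independent and uniform. It is $(\lambda/2+1/q)$-spread, and hence $\lambda$-spread.

Define
$$\mathsf A=\sum_{\ell,i,j}a^\ell_{ij}\chi_i(z^3)\chi_j(z^4)\varphi_\ell(z^5),\qquad \mathsf B=\sum_\ell b_\ell\varphi_\ell(z^5).$$
Write $\partial^i_k$ for the formal derivative in $z^i_k$. For $k\le N_0$, put
$$\Theta_k=\omega_k\partial^1_k\partial^3_k,\qquad\Theta_{N_0+k}=\omega_k\partial^2_k\partial^4_k .$$
Let $\mathrm e_j$ be the $j$th elementary symmetric polynomial. Consider these equations for $P,Q\in F[z]$, with $k$ ranging over $[N_0]$:
$$\partial^i_kP=0\ \ (i\ne1),\qquad\partial^i_kQ=0\ \ (i\ne2),\qquad \mathrm e_{2g}(\Theta_1,\dots,\Theta_{2N_0})(\mathsf APQ)=\mathsf B. \tag{5}$$

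**Claim.** System (5) is solvable if and only if (4) is solvable.

Under the first two conditions of (5), the product rule gives
$$\mathrm e_{2g}(\Theta)(\mathsf APQ)=\sum_{\ell,i,j}a^\ell_{ij}P_iQ_j\,\varphi_\ell(z^5),\qquad P_i=\sum_{|S|=g}\omega_S(\partial_S\chi_i)\,\partial^1_SP,$$
with $Q_j$ defined analogously. Terms with more than $g$ derivatives on a factor $\chi$ vanish.

If $(\xi,\xi')$ solves (4), take $P=\sum\xi_i\varphi_i(z^1)$ and $Q=\sum\xi'_j\varphi_j(z^2)$. By (3), these solve (5).

Conversely, suppose (5) holds. All $z^5$-derivatives of $P_i$ and $Q_j$ vanish. Apply $\partial^5_S$ to the last equation for each $|S|=g$, and evaluate at 0. The $\varphi_\ell$ are linearly independent, so $\xi_i=P_i(0)$ and $\xi'_j=Q_j(0)$ solve (4). This proves the claim.

We now make (5) first order. Introduce unknowns for $\mathsf APQ$, for $\mathsf B$, and for
$$E_{k,j}=\mathrm e_j(\Theta_1,\dots,\Theta_k)(\mathsf APQ).$$
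The $E_{k,j}$ are determined by $E_{k,0}=\mathsf APQ$, by $E_{0,j}=0$ for $j>0$, and by the recurrence
$$E_{k,j}=E_{k-1,j}+\Theta_kE_{k-1,j-1}.$$
Split each second derivative into two first derivatives using one further unknown.

We obtain an equivalent system in unknown polynomials $G_i$, with $G_1=P$ and $G_2=Q$:
$$LJ=0,\qquad G_3=\mathsf AG_1G_2,\qquad G_4=\mathsf B. \tag{6}$$
Here the vector $J$ lists all $G_i$ and their first partial derivatives, and $L$ is a known matrix over $F$.

Let $h=\lceil\sqrt{N+1}\rceil$. There are at most $h^4$ unknowns and at most $h^4$ linear equations. Index each of these sets by $[h]^4$, and index the operators $1,\partial_1,\dots,\partial_N$ by $[h]^2$. Then $J$ is indexed by $[h]^6$. Unused entries of $J$, and unused rows and columns of $L$, are zero.

In the solution built from (4), every entry of $J$ has degree at most 5 along every $v\in\mathcal V$. This is because each entry is a combination of products of at most five derivatives of the $\varphi_i$ and $\chi_i$.

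### 4.2 The proof table

We encode $J(z)$ by multilinear forms of constant degree in $O(N)$ further variables. Compare the tensor test of [ALMSS98] and the encodings in [ABSSW26].

For $a=(a_1,\dots,a_r)\in(F^h)^r$ and $i\in[h]^r$, write $a^i=\prod_k(a_k)_{i_k}$. For $a,c\in(F^h)^4$ and $h\times h$ matrices $U,U_1,\dots,U_6$, define
$$J(z;a,U)=\sum_{i\in[h]^4,\,j\in[h]^2}a^i\,U_j\,J_{(i,j)}(z),$$
$$W(z;c,U_1,\dots,U_6)=\sum_{\ell\in[h]^4}\ \sum_{i,j\in[h]^6}L_{\ell i}\,J_j(z)\,c^\ell\prod_{k=1}^6(U_k)_{i_kj_k}.$$
In the first formula, $U_j$ denotes the entry of $U$ in position $j$.

Put $H=4h+6h^2=O(N)$ and $Z=F^N\times F^H$. We call the two parts of a point *outer* and *inner*. The honest table is $\pi=(J,W,P,Q):Z\to F^4$, where each component ignores the inner coordinates it does not use.

Let $\mathcal U$ be the product of $\mathcal V$ with the uniform distribution on $F^H$. It is $\lambda$-spread. The table $\pi$ has degree at most $d=15$ along every direction of $\mathcal U$.

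We name the components of an arbitrary table in the same way, setting unused inner coordinates to zero. Let $U^\circ$ be the matrix selecting the operator 1, and let $U^v$ be the matrix selecting $\sum_kv_k\partial_k$. Write $G_i(z)$ for $J(z;a,U^\circ)$ at the tuple $a$ of unit vectors indexed by $i$.

Fix distinct $c_0,\dots,c_{3d}\in F$. Choose $\kappa_0,\dots,\kappa_{3d}$ with $p'(0)=\sum_j\kappa_jp(c_j)$ for every polynomial $p$ of degree at most $3d$. The honest table satisfies the following constant number of identities.

- **(I1)** $J$ and $W$ are linear in each inner argument. For each argument we write this as $f(\dots,y+cy',\dots)=f(\dots,y,\dots)+cf(\dots,y',\dots)$.
- **(I2)** $W(z;c,a_1b_1^\top,\dots,a_6b_6^\top)=\big(\sum_{\ell,i}L_{\ell i}c^\ell a^i\big)\,J(z;b_1,\dots,b_4,b_5b_6^\top)$.
- **(I3)** $W(z;c,I,\dots,I)=0$.
- **(I4)** $G_1=P$, $G_2=Q$, $G_3=\mathsf APQ$ and $G_4=\mathsf B$ at $z$.
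- **(I5)** $J(z;a,U^v)=\sum_j\kappa_jJ(z+c_jv;a,U^\circ)$ for $v\in\mathcal V$.

### 4.3 The blocks

Let $\rho\in F^{O(N)}$ collect all free parameters of these identities other than $z$ and $v$. At a given $(z,v,\rho)$, the identities use outer points on the line $z+Fv$. They use inner points $\psi_1,\dots,\psi_p$, where $p$ is an absolute constant.

A block is specified by independent choices of uniform $z$ and $\rho$, of $v\sim\mathcal V$, and of $u,u'\sim\mathcal U$. There are polynomially many blocks. Put $e=p+3$ and
$$\iota(\sigma_0,\dots,\sigma_p,\sigma',\sigma'')=\Big(z+\sigma_0v,\ \sum_{j=1}^p\sigma_j\psi_j\Big)+\sigma'u+\sigma''u'.$$
The image of $\iota$ contains all points used by the identities.

Let $\mathrm{Sat}$ consist of the maps of individual degree at most $d$ that are constant on the fibres of $\iota$ and satisfy (I1)–(I5) at $(z,v,\rho)$. These equations have the required form, since the only product of unknowns is $PQ$ at a single point. Property (a) is immediate.

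For (c), the vectors $(\sigma',\sigma'')$ and $(\tilde\sigma',\tilde\sigma'')$ are linearly independent except with probability at most $2/q$. When they are independent, the inner parts of the two points are uniform and independent of each other, of $\sigma,\tilde\sigma$, and of the outer parts.

The outer part of the first point is uniform and independent of the outer difference. That difference has an independent summand $cv'$, with $c$ uniform and $v'\sim\mathcal V$. Every nontrivial character has expectation in $[0,\lambda]$ on this summand. This proves (c).

### 4.4 Soundness

Suppose a table $f$ violates the inequality in (b). Fix a best $x\in\mathrm{Sat}$ for each block where one exists. All implicit constants below are absolute. We take $\delta$ to be a sufficiently small absolute constant and assume $\lambda,1/q\le\delta$.

**Step 1: correct the table.** Condition on $\sigma''\ne0$. Varying $\sigma'$ traces a line in direction $u$ through a uniform point independent of $u$. The map $x$ has degree at most $d$ on this line, so $\mathbb E_u\delta_u(f)\le2\delta$.

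Lemma 5 gives $f^*$ within distance $O(\delta)$ of $f$, with degree at most $d$ along all but an $O(\delta)$ fraction of $\mathcal U$. Call $v\in\mathcal V$ *good* if this holds along $(v,a)$ for more than half of all $a$. All but an $O(\delta)$ fraction of the $v$ are good.

For good $v$, every $(0,a)$ is a difference of two such directions. Thus every $(cv,a)$ lies in the span of three of them, and $f^*$ has degree at most $3d$ along it.

**Step 2: the identities usually hold.** If $v$ and the outer parts of $u,u'$ are good, then $f^*\circ\iota$ has individual degree at most $3d$. It then either equals $x$ or differs from $x$ on at least half of $F^e$.

By (c), $\iota(\sigma)$ is nearly uniform, so the average disagreement is $O(\delta)$. Hence $f^*\circ\iota=x$ for all but an $O(\delta)$ fraction of blocks. So $f^*$ satisfies (I1)–(I5) at all but an $O(\delta)$ fraction of the triples $(z,v,\rho)$.

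**Step 3: the identities hold exactly.** Take one identity among (I1)–(I4), and view the difference of its two sides as a function of $(z,\rho)$. This function has degree $O(1)$ along $(v,\rho')$, for every good $v$ and every $\rho'$. Indeed, along such a line each queried point traces a curve of degree at most 2 in a translate of the span of $(v,0)$ and two inner directions. The known coefficients also have bounded degree along the line.

These directions are $2\lambda$-spread when $v$ is conditioned to be good and $\rho'$ is uniform. By Lemma 4 and Step 2, the difference is identically zero.

The same argument applies to (I5) with its parameter $v$ fixed: it either holds identically or fails on at least half of the pairs $(z,\rho)$. So it holds identically for all but an $O(\delta)$ fraction of the $v$.

**Step 4: recover formal polynomials.** The good $v$ for which (I5) holds identically have probability greater than $\lambda$. They therefore contain a basis of $F^N$.

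In the coordinates given by this basis, each function $z\mapsto f^*(z,a)$ is represented by a unique polynomial of individual degree at most $3d$. By (I5) for the basis vectors and by (I1), the values $J_j(z)$ of $J$ at unit vectors and unit matrices are the $G_i$ and their formal first derivatives, at all used indices.

By (I2), the value of $W$ at the unit vectors indexed by $\ell$ and the diagonal unit matrices indexed by $j$ is $L_{\ell j}J_j(z)$. Summing over $j$ and using (I1) and (I3) gives $LJ(z)=0$.

Together with (I4), this shows that (6) holds at every $z$. Both sides of each equation have individual degree at most $6d+3<q$ in the chosen coordinates. So (6) holds formally, and the formula is satisfiable. This proves (b). ∎

## 5. From the game to expansion

**Theorem 8.** There is an absolute constant $w$ such that the following holds for all $C\ge1$, $\tau\in(0,1)$ and all sufficiently small $\alpha=2^{-t}$. For some rational $\beta\in(0,\alpha]$, the following cases are NP-hard to distinguish for a multiset of $w$-tuples, called *edges*, on a set $V$.

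- **Yes:** some $X\subseteq V$ with $\mu(X)=\alpha$ contains at least a $\beta$ fraction of the edges.
- **No:** every $X\subseteq V$ with $\mu(X)\le C\alpha$ contains less than a $\tau\beta$ fraction of the edges.

**Theorem 8 implies Theorem 3.** Choose $C$ with $\exp(-C\gamma/2)\le\gamma$, and choose $\alpha\le\gamma$. Let $A$ be the multiset of edges, and let $B=V^R$ with $R=\lfloor\gamma/\alpha\rfloor$. Join an edge to each $R$-tuple that meets it. Then
$$\mu(\mathcal N(S))=1-\big(1-\mu(\textstyle\bigcup S)\big)^R.$$
In the Yes case, the edges inside $X$ give a value at most $R\alpha\le\gamma$. In the No case, $\mu(S)\ge\tau\beta$ forces $\mu(\bigcup S)>C\alpha$, which gives a value at least $1-\gamma$.

We now prove Theorem 8. The Fourier analysis of a homogeneous linear test follows the approach of [K06, KS16]. Separating rank one from higher rank over $\mathbb F_2$ is an idea used for the minimum distance problem in [AK14].

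### 5.1 Parameters and repetition

Put $w_0=(d+1)^{2e}$ and $w=2w_0+1$. Choose an integer $r$, and then $\alpha=2^{-t}$, such that
$$(2/3)^rC^{w-1}\le\tfrac\tau4(3/4)^r,\qquad C^w\alpha\le\tfrac\tau4(3/4)^r.$$
Put $\beta=(3/4)^r\alpha^{w-1}$ and $\eta=\tau\beta/8$.

Proposition 7 defines a two-prover game. The first prover receives a block and must answer with some $x\in\mathrm{Sat}$. The second receives $\iota(\sigma)$ and must answer with $x(\sigma)$. This is a *projection game*: given the questions and the first answer, at most one second answer is accepted.

We use Rao's parallel repetition theorem [R11]: *if a projection game has value at most $1-\delta$, then its $k$-fold repetition has value at most $\exp(-c\delta^2k)$, where $c>0$ is an absolute constant.* Choose $k$ so that this bound is at most $\eta^3$.

None of these constants depends on $\lambda$ or $q$. We choose those two last. The symbol $o(1)$ denotes a quantity that becomes arbitrarily small when $\lambda$ is small and $q$ is then large, uniformly in the input.

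Let $\Gamma$ be a $k$-tuple of independent random blocks, and put $\Sigma=F^{ek}$. Taking products gives a map $\iota_\Gamma:\Sigma\to Z^k$ and a set $\mathrm{Sat}_\Gamma$ of maps $\Sigma\to F^{4k}$. If the formula is unsatisfiable, then every function $f:Z^k\to F^{4k}$ satisfies
$$\mathbb E_\Gamma\max_{x\in\mathrm{Sat}_\Gamma}\Pr_\sigma[x(\sigma)=f(\iota_\Gamma(\sigma))]\le\eta^3. \tag{7}$$
By averaging, this also holds for a randomized $f$.

### 5.2 Linearization

For $x\in F^{4k}$, let $\nu(x)\in Y=F^\Lambda$ list the quantities
$$1,\qquad x_i,\qquad x_ix_j^{2^l}\quad(0\le l\le s/2).$$
Thus $\Lambda=O(k^2\log q)$. The coordinates corresponding to the $x_i$ form the *linear part* of an element of $Y$.

Let $\bar x$ be the binary vector consisting of 1 followed by the bits of $x$ in a fixed basis. Then $\nu(x)$ is an $\mathbb F_2$-linear function of $\bar x\bar x^\top$. The converse also holds, because
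$$\mathrm{Tr}(ax_i)\,\mathrm{Tr}(bx_j)=\sum_{l=0}^{s-1}\mathrm{Tr}\big(ab^{2^l}x_ix_j^{2^l}\big),$$
and $x_ix_j^{2^l}=(x_jx_i^{2^{s-l}})^{2^l}$ handles the terms with $l>s/2$.

So there is an injective $\mathbb F_2$-linear map $M$, defined on the $\mathbb F_2$-span of the $\nu(x)$, with $M(\nu(x))=\bar x\bar x^\top$. Every matrix in its image is symmetric and has diagonal equal to its first row. A rank-one matrix of this kind has the form $\bar x\bar x^\top$. Hence **$M(y)$ has rank one exactly when $y=\nu(x)$ for some $x$.**

Now consider all products $x:\Sigma\to F^{4k}$ of $k$ maps $F^e\to F^4$ of individual degree at most $d$. As $x$ varies, each coordinate of $\nu\circ x$ spans an $F$-space of functions on $\Sigma$. This space has dimension at most $w_0$ and consists of polynomials of total degree at most $2de\sqrt q$.

Let $\mathcal K$ be the product of these $\Lambda$ spaces, viewed as a space of functions $\Sigma\to Y$. Put $\zeta=2de/\sqrt q$.

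- **(K1)** Distinct members of $\mathcal K$ agree on at most a $\zeta$ fraction of $\Sigma$. This is the Schwartz–Zippel lemma.
- **(K2)** Evaluation at $w_0$ independent random points is injective on $\mathcal K$, except with probability at most $\Lambda w_0\zeta=o(1)$. Indeed, in each coordinate space, a new point shrinks a nonzero kernel except with probability at most $\zeta$.

Call $\nu\circ x$ *genuine* if $x\in\mathrm{Sat}_\Gamma$. Let $K_\Gamma\subseteq\mathcal K$ be the $\mathbb F_2$-span of the genuine functions.

Define a random subspace $K\subseteq K_\Gamma$ by imposing $r$ independent equations
$$a^\top M(y(\sigma))\,b=0,$$
each with a uniform $\sigma\in\Sigma$ and uniform binary vectors $a,b$.

**Lemma 9.** A genuine $y$ lies in $K$ with probability $(3/4)^r$. Any other nonzero $y\in K_\Gamma$ lies in $K$ with probability at most $(2/3)^r$.

*Proof.* For a binary matrix $M$ of rank $j$, we have $\Pr[a^\top Mb=0]=\frac12+2^{-j-1}$. This proves the first statement.

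Let $y\in K_\Gamma$ be nonzero and not genuine, and let $x$ be its linear part. The equations defining $\mathrm{Sat}_\Gamma$ are homogeneous linear equations in $\nu\circ x$, so they hold throughout $K_\Gamma$. Thus $y=\nu\circ x$ would imply $x\in\mathrm{Sat}_\Gamma$. Hence $y\ne\nu\circ x$.

If $M(y(\sigma))$ has rank at most one, then $y(\sigma)$ is either $0$ or $\nu(x(\sigma))$. By (K1), this has probability at most $2\zeta$. Each equation therefore holds with probability at most $5/8+2\zeta\le2/3$. ∎

### 5.3 The hypergraph

The vertex set is
$$V=Z^k\times\mathrm{Hom}_{\mathbb F_2}(Y,\mathbb F_2^t).$$
Generate an edge as follows.

1. Choose $\Gamma$ and $K$, and independent uniform points $\sigma_1,\dots,\sigma_w\in\Sigma$.
2. Choose linear maps $B_1,\dots,B_w:Y\to\mathbb F_2^t$ uniformly, subject to $\sum_jB_j\,y(\sigma_j)=0$ for all $y\in K$.
3. Output the $w$ vertices $(\iota_\Gamma(\sigma_j),B_j)$.

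There are polynomially many $\Gamma$. All other choices range over sets of constant size. So this distribution is uniform on a multiset computable in polynomial time.

**Completeness.** Apply $\pi$ coordinatewise to $Z^k$, and put
$$X=\{(z,B):B\,\nu(\pi(z))=0\}.$$
Since $\nu$ is never zero, $\mu(X)=\alpha$.

The function $y=\nu\circ\pi\circ\iota_\Gamma$ is genuine, so it lies in $K$ with probability $(3/4)^r$. When it does, $(B_jy(\sigma_j))_j$ is uniform on a subspace of the tuples with sum zero. It is therefore zero with probability at least $\alpha^{w-1}$. Thus $X$ contains at least a $\beta$ fraction of the edges.

### 5.4 Soundness

Suppose the formula is unsatisfiable and $\mu(X)\le C\alpha$. Put $f_z(B)=1_X(z,B)$.

The characters of $B$ are $(-1)^{\sum_i(By_i)_i}$, indexed by $\mathbf y=(y_1,\dots,y_t)\in Y^t$. Since $f_z$ is $\{0,1\}$-valued,
$$|\hat f_z(\mathbf y)|\le\hat f_z(0),\qquad\sum_{\mathbf y}\hat f_z(\mathbf y)^2=\hat f_z(0)\le1. \tag{8}$$

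For a tuple of functions $\mathbf y\in K_\Gamma^t$, define
$$F_{\mathbf y}(\sigma)=\big|\hat f_{\iota_\Gamma(\sigma)}(\mathbf y(\sigma))\big|,\qquad a(\mathbf y)=\mathbb E_\sigma F_{\mathbf y}(\sigma),\qquad\alpha_\Gamma=a(0).$$
Then $a(\mathbf y)\le\alpha_\Gamma$.

The quantity $\alpha_\Gamma$ is the average of $z\mapsto\hat f_z(0)$ along $\iota_\Gamma$. Apply Proposition 7(c) in each of the $k$ coordinates, and expand this function in characters. This gives
$$\mathbb E_\Gamma(\alpha_\Gamma-\mu(X))^2\le\lambda+O(k/q)=o(1). \tag{9}$$

Expand $\prod_jf_{\iota_\Gamma(\sigma_j)}(B_j)$ in characters and average over the $B_j$. The surviving terms are those indexed by $(\mathbf y(\sigma_1),\dots,\mathbf y(\sigma_w))$ with $\mathbf y\in K^t$.

Let $\mathcal D$ be the event that evaluation is injective on $\mathcal K$ both at $\sigma_1,\dots,\sigma_{w_0}$ and at $\sigma_{w_0+1},\dots,\sigma_{2w_0}$. By (K2),
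$$\Pr[\text{edge}\subseteq X]\le o(1)+\mathbb E\Big[1_{\mathcal D}\sum_{\mathbf y\in K^t}\prod_{j=1}^wF_{\mathbf y}(\sigma_j)\Big]. \tag{10}$$
Call $\mathbf y$ *heavy* if $a(\mathbf y)>\eta$, and *light* otherwise.

**Light terms.** On $\mathcal D$, Cauchy–Schwarz, injectivity and (8) give
$$\sum_{\mathbf y}\prod_{j\le2w_0}F_{\mathbf y}(\sigma_j)\le\Big(\sum_{\mathbf y}\prod_{j\le w_0}F_{\mathbf y}(\sigma_j)^2\Big)^{1/2}\Big(\sum_{\mathbf y}\prod_{w_0<j\le2w_0}F_{\mathbf y}(\sigma_j)^2\Big)^{1/2}\le1 .$$
The last point $\sigma_w$ is independent of the others. Averaging over it shows that the light terms contribute at most $\eta$ to (10).

**Heavy terms.** Drop $1_{\mathcal D}$. For fixed $\Gamma$, the heavy terms contribute at most
$$\sum_{\mathbf y\text{ heavy}}\Pr[\mathbf y\in K^t]\;a(\mathbf y)^w.$$

By (K1), any $\ell$ distinct tuples take distinct values at all but an $\ell^2\zeta$ fraction of the points. By (8), they therefore satisfy
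$$\sum a(\mathbf y)^2\le\mathbb E_\sigma\sum F_{\mathbf y}(\sigma)^2\le\alpha_\Gamma+\ell^3\zeta.$$
For large $q$, this rules out $\lceil2/\eta^2\rceil$ heavy tuples. Applying it to the set of all heavy tuples then gives
$$\sum_{\mathbf y\text{ heavy}}a(\mathbf y)^w\le\alpha_\Gamma^{w-1}+o(1). \tag{11}$$

There are three kinds of heavy tuple.

1. **$\mathbf y=0$.** It contributes at most $\alpha_\Gamma^w$.

2. **The $\mathbb F_2$-span of the components of $\mathbf y$ contains a nonzero function that is not genuine.** By Lemma 9 and (11), these tuples contribute at most $(2/3)^r\alpha_\Gamma^{w-1}+o(1)$.

3. **All other nonzero tuples.** A sum of two distinct genuine functions has constant coordinate 0, so it is not genuine. Hence all nonzero components of $\mathbf y$ equal a single $\nu\circ x$ with $x\in\mathrm{Sat}_\Gamma$.

To bound the third kind, define a randomized strategy for the second prover. On question $z$, choose $\mathbf y\in Y^t$ with probability $\hat f_z(\mathbf y)^2$, and return the linear part of its first nonzero component. In all remaining cases, answer arbitrarily.

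If $\Gamma$ has a heavy tuple of the third kind, this strategy agrees with the associated $x$ with probability at least $\mathbb E_\sigma F_{\mathbf y}(\sigma)^2\ge\eta^2$. By (7), at most an $\eta$ fraction of the $\Gamma$ have such a tuple. By (11), the third kind contributes at most $\eta+o(1)$ on average.

Summing all contributions and using (9), we obtain
$$\Pr[\text{edge}\subseteq X]\le(C\alpha)^w+(2/3)^r(C\alpha)^{w-1}+2\eta+o(1)\le\tfrac34\tau\beta+o(1).$$
For suitable constants $\lambda$ and $q$, this is less than $\tau\beta$. This proves Theorem 8, and with it Theorems 1–3. ∎

## 6. Further consequences

**Corollary 10.** Minimum $k$-Union and Maximum Balanced Biclique are NP-hard to approximate within any constant factor. Densest $k$-Subgraph is NP-hard to approximate within some constant factor greater than 1.

Khot [K06] ruled out approximation schemes for the last two problems under a subexponential-time assumption. Constant-factor NP-hardness of Densest $k$-Subgraph is still described as unestablished in [D26].

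*Proof.* For Minimum $k$-Union, use Theorem 8 with $k$ equal to a $\beta$ fraction of the edges.

For Balanced Biclique, take the bipartite complement of the graph in Theorem 3, with rational $\gamma$. Duplicate vertices so that $\beta|A|=(1-\gamma)|B|$. The gap is at least $\min(1/\tau,(1-\gamma)/\gamma)$.

For Densest $k$-Subgraph, use Theorem 8 with $C=2w(4w+1)$ and $\tau=1/4$. Let $E$ be the multiset of edges. Join each $(v_1,\dots,v_w)\in E$ to the elements $(v_j,j)$ of $V'=V\times[w]$. Replace each element of $V'$ by $a$ copies and each element of $E$ by $b$ copies. Choose $a$ and $b$ so that $n'=\beta b|E|$ is an integer equal to $4w\alpha a|V'|$. Put $k=(1+\frac1{4w})n'$.

In the Yes case, some $k$ vertices span $wan'$ edges. In the No case, take any $k$ vertices. The elements of $V'$ with at least half of their copies chosen project to a subset of $V$ of measure at most $C\alpha$. So all but $n'/4$ of the chosen copies of elements of $E$ have at most $(w-\frac12)a$ chosen neighbours. The $k$ vertices therefore span at most
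$$(w-\tfrac12)ak+an'/8\le(w-\tfrac18)an'$$
edges. ∎

The constant $\varepsilon_0$ in Theorem 2 is very small. Determining the optimal approximation ratio for each fixed $m$ remains open.
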